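# Floating in every position at densities other than one half, and the Barker–Larman problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge3$ we construct origin-symmetric, real-analytic, strictly convex bodies, other than balls, that float in equilibrium in every position. The densities obtained have positive Lebesgue measure in every subinterval of $(0,1)$. Convex examples were previously known only at density $1/2$, where they cannot be symmetric. The same construction answers the Barker–Larman problem on non-central sections negatively, and disproves the conjecture that only balls have a spherical convex floating body, again for all $d\ge3$.

## 1. Introduction

### Three questions

**Ulam's problem.** A convex body $K\subset\mathbb R^d$ of density $\mathcal D\in(0,1)$ *floats in every position* if, whenever a hyperplane cuts off a cap of volume $\mathcal D|K|$, the line through the centroids of $K$ and of the cap is perpendicular to the hyperplane. Problem 19 of the Scottish Book asks whether $K$ must be a ball.

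In the plane, counterexamples were found by Auerbach [A] for $\mathcal D=1/2$ and by Wegner [W1] for other densities. Bialy, Bor and Tabachnikov [BBT] developed the centroaffine counterpart of Wegner's work. Their curves, with $\det(\gamma(\theta),\gamma(\theta+\alpha))$ constant, bifurcate from the circle at the roots of $\tan k\alpha=k\tan\alpha$. Both families come from completely integrable equations.

For $d\ge3$ the best known results are these.

- A centrally symmetric solution with $\mathcal D=1/2$ is a ball (Schneider [S], Falconer [F]; see also [FSWZ]).
- There are non-symmetric convex solutions with $\mathcal D=1/2$ (Ryabogin [R]).
- For $d=3$ and $\mathcal D\ne1/2$, Wegner [W2] gave a formal power series, under unproved hypotheses on Legendre functions. No convex solution other than the ball was known for any $\mathcal D\neq 1/2$.

**The Barker–Larman problem** [BL]. Suppose two convex bodies contain a sphere in their interiors, and their sections by every tangent hyperplane of the sphere have equal volumes. Must the bodies coincide? For $d\geq3$ this was open even when one body is a concentric ball. In $\mathbb R^4$, Haddad and Ryabogin [HR] proved a partial affirmative result. Haddad [H] treated the question as a bifurcation problem and constructed an approximate counterexample in $\mathbb R^4$.

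**Spherical floating bodies.** The convex floating body of $K$ is what remains after all caps of a given volume are removed. Florentin, Schütt, Werner and Zhang [FSWZ, §2.1] conjectured that if it is a ball, then $K$ is a ball. They proved this for $d=2$. The question also appears in [HSW].

### Results

Let $\mathbb B$ be the unit ball. Let $\mathcal K^d$ be the class of origin-symmetric convex bodies of revolution in $\mathbb R^d$ that have real-analytic boundary of positive Gauss curvature and are **not** balls. Call a subset of $(0,1)$ *large* if it contains a Borel set having positive measure in every subinterval.

**Theorem A.** *For every $d\ge3$, the set of densities at which some $K\in\mathcal K^d$ floats in every position is large. For $d=3$, it has $\frac12-\frac5{7\sqrt7}\approx0.23$ as a point of Lebesgue density.*

**Theorem B.** *For every $d\ge3$ and all $t$ in a large set, some $K\in\mathcal K^d$ contains $t\mathbb B$ in its interior and has the same section volume as $\mathbb B$ on every hyperplane tangent to $t\mathbb B$.*

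**Theorem C.** *For every $d\ge3$ and all $t$ in a large set, there is $K\in\mathcal K^d$ such that every hyperplane tangent to $t\mathbb B$ cuts caps of equal volume from $K$ and $\mathbb B$. Hence $t\mathbb B$ is a convex floating body of $K$.*

We do not determine the exact sets of parameters for which such bodies exist.

### Method

The bodies bifurcate from the ball at zeros of Gegenbauer polynomials. The linearized equations have small divisors, so the ordinary implicit function theorem does not apply.

As in [BBT], we parametrize the meridian so that the relevant chords correspond to a constant shift of the parameter. The main new point is that the linearized operator is then, up to two multipliers, a spherical convolution plus terms of lower order. This holds on the whole sphere, including the poles (§4). We invert this operator and apply Newton's method.

The second-order calculation in §5 extends that of [W2]. Straightening a linearized operator before inverting it is in the spirit of [IPT]. The symmetric Neumann series of §6 follows an idea of Berti and Bolle [BB].

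## 2. A common formulation

Put $\chi_i(x)=x_+^i/i!$ for $i\ge0$, and extend to negative $i$ by $\chi_{i-1}=\chi_i'$. The distribution $\chi_i$ is homogeneous of degree $i$, and $x\chi_i=(i+1)\chi_{i+1}$. For a unit vector $\nu$ let
$$\Phi_i(K;\nu,h)=\int_K\chi_i(x\cdot\nu-h)\,dx,\qquad \beta_i(h)=\Phi_i(\mathbb B;\nu,h).$$
Thus $\Phi_{-1}$ is a section volume, $\Phi_0$ is a cap volume, and $\partial_h\Phi_i=-\Phi_{i-1}$. These quantities are smooth in all the data when $\partial K$ is smooth and transverse to the hyperplane.

For $t\in(0,1)$ consider three problems.

- **$(P_j)$, for $j=-1,0$:** $\Phi_j(K;\nu,t)=\beta_j(t)$ for all $\nu$.
- **$(P_1)$:** for every $\nu$, the number $h$ defined by $\Phi_0(K;\nu,h)=\beta_0(t)$ satisfies $\Phi_1(K;\nu,h)+\beta_0(t)(h-t)=\beta_1(t)$.

Fix $d\ge3$ and $j\in\{-1,0,1\}$. Put
$$\lambda=\tfrac{d-2}2,\qquad\mu=\lambda+j+1.$$
Let $R_n^\mu=C_n^\mu/C_n^\mu(1)$ denote the normalized Gegenbauer polynomials, and write $R_n=R_n^\lambda$. Points of $\mathbb S=\partial\mathbb B$ are written $\omega=(u,\omega')$ and $\xi=(v,\xi')$, with $u=\cos\varphi$ and $v=\cos\theta$.

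**Theorem 1.** *For every $t_*$ in a dense subset of $(0,1)$ there are an even integer $p\geq2$, a number $\sigma\ne0$, and a Borel set $\mathcal C\subset\mathbb R\setminus\{0\}$ of Lebesgue density one at $0$ with the following property. For every $\varepsilon\in\mathcal C$, problem $(P_j)$ with $t=t_*+\varepsilon$ has a solution in $\mathcal K^d$ whose radial function is $1+\varepsilon\sigma R_p(u)+O(\varepsilon^2)$.*

Theorems B and C follow from the cases $j=-1$ and $j=0$. Theorem A is deduced from the case $j=1$ in §8.

## 3. Choosing the bifurcation point

### Classical facts

The facts quoted here can be found in [Sz] and [AAR, Chapters 6 and 9].

Let $T_i(t)g(\xi)=\int_{\mathbb S}\chi_i(\omega\cdot\xi-t)g(\omega)\,d\omega$. By the Funk–Hecke formula, $T_i(t)R_n=\kappa_{i,n}(t)R_n$, and $\kappa_{i,n}'=-\kappa_{i-1,n}$. For $i\ge-1$ we have $\kappa_{i,0}>0$, and Rodrigues' formula gives
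$$\kappa_{i,n}(t)=C_{d,i}\,(1-t^2)^{\lambda+i+1/2}R^{\lambda+i+1}_{n-i-1}(t),\qquad n\ge i+1,\tag{1}$$
with $C_{d,i}>0$.

Write $\langle n\rangle=1+|n|$ and $\Lambda_n(\alpha)=\langle n\rangle^\mu\kappa_{j,n}(\cos\alpha)$. Apply Darboux's asymptotic formula [Sz, Theorem 8.21.8] to (1) and its derivative. Locally uniformly in $\alpha\in(0,\pi)$, it gives $\kappa_{i,n}(\cos\alpha)=O(\langle n\rangle^{-\lambda-i-1})$ and
$$\Lambda_n=C_*(\alpha)\cos x_n+O(1/n),\qquad \Lambda_n'=-nC_*(\alpha)\sin x_n+O(1).\tag{2}$$
Here $C_*(\alpha)>0$ and $x_n=(n+\lambda)\alpha-\mu\pi/2$.

By Dougall's linearization formula [AAR, §6.8], $R_mR_n$ is a convex combination of the $R_l$ with $|m-n|\le l\le m+n$. For $p$ even and $l\ge p$, that formula gives the coefficient of $R_l$ in $R_pR_l$ as
$$\rho_l=\rho_\infty\prod_{i=1}^{p/2}\frac{(l+\lambda)^2-(i+\lambda-1)^2}{(l+\lambda)^2-i^2},$$
where $\rho_\infty>0$ is the mean of $R_p(\cos\theta)$ over $\theta$.

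If $\lambda\ge1$, then $\rho_l$ is positive and nondecreasing in $l$. If $\lambda=1/2$, the product is at least $1$. Replacing $i-\frac12$ by $i-1$ makes it telescope and shows that it is at most $4/3$. In all cases,
$$2\rho_l/\rho_p-1\ge\tfrac12\qquad(p\le l\le\infty).\tag{3}$$

### Admissible zeros

For $t_*=\cos\alpha_*\in(0,1)$, define the set of resonant degrees
$$\mathcal R=\{l\text{ even}:\kappa_{j,l}(t_*)=0\}.$$
Gegenbauer polynomials have simple zeros, so $\kappa_{j-1,l}(t_*)\ne0$ for $l\in\mathcal R$.

Let $M_*=T_0(t_*)/\beta_{-1}(t_*)$ if $j=1$, and $M_*=0$ otherwise. Call $t_*$ *admissible* if the following hold.

- **(A1)** $\mathcal R$ is nonempty, and distinct elements of $\mathcal R$ differ by more than $p:=\min\mathcal R$.
- **(A2)** The eigenvalue $\varpi$ of $M_*$ on $R_p$ is different from $t_*$.
- **(A3)** Either $\alpha_*/\pi$ is irrational, or we are in the *exceptional case*: $(d,j)=(4,-1)$ and $\alpha_*/\pi$ has reduced denominator $p+1$.

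We do not need to know that $\mathcal R=\{p\}$, or even that $\mathcal R$ is finite.

**Lemma 2.** *Admissible numbers are dense in $(0,1)$. For $(d,j)=(3,1)$, the number $1/\sqrt7$ is admissible.*

*Proof.* For even $p$ write $n=p-j-1=2m+\iota$ with $\iota\in\{0,1\}$. The rational polynomial $R_n^\mu(x)/x^\iota$ has degree $m$ in $x^2$. It is proportional to each of
$${}_2F_1(-m,m+\iota+\mu;\iota+\tfrac12;x^2),\qquad{}_2F_1(-m,m+\iota+\mu;\mu+\tfrac12;1-x^2).$$
We first show that it is irreducible, as a polynomial in $x^2$, for infinitely many $m$.

If $2\mu$ is odd, choose $m$ so that $2(m+\iota+\mu)$ is prime. In the first expression the constant term is $1$, and every other coefficient has valuation $1$ at this prime.

If $\mu$ is an integer, choose $m$ so that $2m+2\mu-1$ is prime, and note that $\iota<\mu$. In the second expression the top coefficient has valuation $-1$, and all the others have valuation $0$.

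In both cases Eisenstein's criterion gives irreducibility. Let $t_*$ be any positive zero of $R_n^\mu$, so that $t_*^2$ has degree $m$ over $\mathbb Q$. By (2), these zeros become dense as $m\to\infty$.

*(A1).* By (1) and the degree of $t_*^2$, we have $p=\min\mathcal R$. The monic Gegenbauer polynomials of parameter $\mu$ satisfy
$$V_{i+1}=xV_i-b_iV_{i-1},\qquad 4b_i=1-\frac{\mu(\mu-1)}{(i+\mu)(i+\mu-1)}>0.$$
Suppose $V_l(t_*)=V_{l+k}(t_*)=0$ with $k>0$ even. Then $V_{l+1}(t_*)\ne0$. Running the recurrence from $l$ shows that $t_*$ is a zero of an odd rational polynomial
$$x^{k-1}-(b_{l+2}+\dots+b_{l+k-1})x^{k-3}+\cdots.$$
Hence $k\ge2m+2$. For $j=-1$ we have $p=2m$, so $k>p$.

For $j\ge0$ we have $p=2m+2$. If $k=p$, comparison with the minimal polynomial of $t_*^2$ gives
$$b_{l+2}+\dots+b_{l+2m+1}=b_1+\dots+b_{n-1}.$$
This is impossible, because $n-1\le2m$ and the $b_i$ increase strictly when $\mu>1$.

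*(A2).* Only $j=1$ needs proof. The divergence theorem gives $\kappa_{0,1}=\beta_{-1}$, so $\varpi=R_{p-1}^{\lambda+1}(t_*)$ by (1). The rational polynomial $R^{\lambda+1}_{p-1}(x)/x-1$ has degree $m$ in $x^2$ and vanishes at $x^2=1$. It therefore cannot vanish at $t_*$.

*(A3).* If $\alpha_*/\pi$ is rational, then $4t_*^2$ is an algebraic integer. Its trace is
$$\frac{n(n-1)}{n+\mu-1}=n-\mu+\frac{\mu(\mu-1)}{n+\mu-1}.$$
For large $n$ this is not an integer unless $\mu=1$. If $\mu=1$, then $(d,j)=(4,-1)$, the number $p+1$ is prime, and $\sin(p+1)\alpha_*=0$. This is the exceptional case.

Finally, for $(d,j)=(3,1)$ and $p=4$ we have $m=1$ and $t_*^2=1/7$. The proofs of (A1) and (A2) apply, and $4/7$ is not an algebraic integer. ∎

From now on $t_*$ is admissible and $t=t_*+\varepsilon$. Put $T=T_j(t_*)$, and let $\Pi$ be the projection onto the span of the $R_l$ with $l\in\mathcal R$. Then $\Pi T=T\Pi=0$.

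## 4. The equations and their linearization

### Unknowns

The unknown is $U=(\gamma,\alpha,\psi)$, where:

- $\gamma(\varphi)=(X,Y)$ is a plane curve with $X$ even, $Y$ odd, and $\gamma(\varphi+\pi)=-\gamma(\varphi)$;
- $\alpha$ is a real number;
- $\psi$ is an auxiliary even $\pi$-periodic function.

The *base point* is $U_*=((\cos,\sin),\alpha_*,0)$, with $\varepsilon=0$. Even functions of $\varphi$ or $\theta$ are identified with functions of $u$ or $v$. A prime on such a function denotes the angular derivative. We write $f_\pm(\theta)=f(\theta\pm\alpha)$ and $c=\cos\alpha$.

Write $Y=a(u)\sin\varphi$. The body $K$ with meridian $\gamma$ has its boundary parametrized by
$$P(\omega)=(X(u),a(u)\omega').$$
Let $x\cdot\nu(\theta)=h(\theta)$ be the line through $\gamma_-(\theta)$ and $\gamma_+(\theta)$, with unit normal $\nu$ close to $(\cos\theta,\sin\theta)$. By symmetry, $h=h(v)$ and $\nu=(\nu_1(v),b(v)\sin\theta)$. Rotation about the axis gives hyperplanes with normals $\nu(\xi)=(\nu_1(v),b(v)\xi')$. Every direction occurs among these normals. We abbreviate $\Phi_i=\Phi_i(K;\nu(\theta),h(\theta))$.

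### Norms

For a function of one or two angles, put
$$\|f\|_{r,s}=\sum_k|\hat f(k)|\,e^{r|k|}\langle k\rangle^s,\qquad0\le r\le1,\quad s\geq0,$$
where $|k|$ is the $\ell^1$ norm. These are Banach algebra norms.

Call a function-valued expression in $(U,\varepsilon)$ *regular* if the following holds. For all $s,k$ there are $s',C$, independent of $r$, such that the expression is a $C^k$ map from
$$\{\|U-U_*\|_{r,s'}+|\varepsilon|<1/C\}$$
to the space with norm $\|\cdot\|_{r,s}$, with derivatives of order at most $k$ bounded by $C$. We use the same term for expressions that also depend linearly or bilinearly on further functions, measured in $\|\cdot\|_{r,s'}$. Thus a regular expression may lose finitely many derivatives, but it loses no width of analyticity.

Two rules produce regular expressions.

**(R1)** Sums and products of regular expressions are regular. So are analytic functions of regular expressions that are constant at the base point.

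**(R2)** Let a linear operator depend smoothly on $\alpha$ and send each trigonometric monomial of degree $n$ to a trigonometric polynomial of degree at most $n+C$. Suppose the sup norm of this polynomial, and of each of its $\alpha$-derivatives, is polynomially bounded in $n$. Then the operator preserves regularity.

Rule (R1) is the Banach algebra property. Rule (R2) holds because $\|f\|_{r,s}\le C_se^{rn}\langle n\rangle^{s+2}\|f\|_\infty$ for $f$ of degree at most $n$.

Rule (R2) covers differentiation, shifts by $\alpha$, restriction to $\varphi=\theta\pm\alpha$, and division of an odd function by $\sin\theta$. It also shows that
$$T_i[B]g(v):=\int_{\mathbb S}\chi_i(\omega\cdot\xi-c)B(u,v)g(u)\,d\omega$$
is regular and bilinear in $(B,g)$. Indeed, the integral sends a product $B_1(u)B_2(v)$ to $B_2\,T_i(c)B_1$, and $T_i(c)$ is diagonal in the basis $R_n$. Conversion between Fourier expansions and expansions in the $R_n$ costs only a fixed number of derivatives, since $|R_n|\le1$ and $\|R_n\|_{L^2(\mathbb S)}^{-1}$ grows polynomially.

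We need one further operation. Put $u_\pm=\cos(\theta\pm\alpha)$, $y=c-uv$, and
$$Q=(1-u^2)(1-v^2)-y^2=-(u-u_+)(u-u_-).$$
For a function $G(u,v)$ let $G_\pm=G(u_\pm,v)$ and $\bar G=(G_++G_-)/2$. Division by $Q$ in the variable $u$ gives
$$G=Q\,G^\sharp+\bar G+(u-cv)\frac{G_+-G_-}{u_+-u_-}.\tag{4}$$
The map $G\mapsto G^\sharp$ does not increase total degree. It is minus the second divided difference at the points $u,u_+,u_-\in[-1,1]$, so Markov's inequality gives the bounds required in (R2).

In particular, $a,b,\nu,h$ are regular. All kernels below are invariant under $(u,v)\mapsto(-u,-v)$, so their operators preserve even functions of $u$.

### The structure of the integral operators

Define
$$L_i[B]g(v)=\int_{\mathbb S}\chi_i\big(P(\omega)\cdot\nu(\xi)-h(v)\big)B(u,v)g(u)\,d\omega,\qquad L_i=L_i[1].$$

**Lemma 3.** *For each $i\ge-1$,*
$$T_i[QB]=2(i+1+\lambda)\,T_{i+1}[yB]+(i+2)(i+1+2\lambda)\,T_{i+2}[B],\tag{5}$$
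$$L_i[B]=\sum_{l=i}^{2i+1}T_l[A_{il}B].\tag{6}$$
*The functions $A_{il}(u,v)$ are regular. At the base point, $A_{ii}=1$ and the other $A_{il}$ vanish. If $d=4$, then $A_{-1,-1}=1/(ab)$. Moreover, $\Phi_{i-1}$ is regular.*

*Proof.* By continuity we may assume $|v|<1$. Put $\Omega=\sqrt{(1-u^2)(1-v^2)}$. The average of $\chi_i(\omega\cdot\xi-\tau)$ over the parallel $\omega_1=u$ is
$$\mathsf k_i(\tau)=C\int_{-1}^1\chi_i(\Omega z+uv-\tau)(1-z^2)^{\lambda-1}dz.$$
In particular,
$$\mathsf k_{-1}(\tau)=C\,\Omega^{1-2\lambda}\big(\Omega^2-(\tau-uv)^2\big)^{\lambda-1}$$
where the last bracket is positive, and $\mathsf k_{-1}(\tau)=0$ where it is negative.

Put $x=\Omega z-y$, so that $\Omega^2(1-z^2)=Q-2yx-x^2$. The integral of $\frac d{dz}\big[(1-z^2)^\lambda\chi_{i+1}(x)\big]$ vanishes. Hence $(Q-2yx-x^2)\chi_i(x)$ and $2\lambda(x+y)\chi_{i+1}(x)$ have the same average. Using $x\chi_i=(i+1)\chi_{i+1}$, we obtain (5).

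Next,
$$P\cdot\nu-h=ab\,(\omega\cdot\xi-\tau),\qquad\tau(u,v)=uv+\frac{h-X\nu_1}{ab}.$$
The points $\gamma_\pm$ lie on the line $x\cdot\nu=h$, so $\tau(u_\pm,v)=c$. By (4), $\tau=c+Qq$, where $q$ is regular and vanishes at the base point. For $0\le s\le1$,
$$\Omega^2-(c+sQq-uv)^2=Q\,Z_s,\qquad Z_s=1-2syq-s^2Qq^2.$$
The factor $Z_s$ is close to $1$. Therefore, when $Q\ne0$, the segment from $c$ to $\tau$ meets no singularity of $\mathsf k_i$, and
$$\mathsf k_{-1}(c+sQq)=Z_s^{\lambda-1}\mathsf k_{-1}(c).$$
This proves (6) for $i=-1$, with $A_{-1,-1}=Z_1^{\lambda-1}/(ab)$.

For $i\ge0$, Taylor's formula gives
$$\mathsf k_i(\tau)=\sum_{l=0}^i\frac{(-Qq)^l}{l!}\mathsf k_{i-l}(c)+(-Qq)^{i+1}\mathsf k_{-1}(c)\int_0^1\frac{(1-s)^i}{i!}Z_s^{\lambda-1}ds.$$
By the recurrence behind (5), $Q^l\mathsf k_{i-l}(c)$ is a combination of $\mathsf k_i(c),\dots,\mathsf k_{i+l}(c)$ with coefficients polynomial in $y$. Multiplying by $(ab)^i$ proves (6).

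Finally, let $N_K$ be the outer unit normal of $K$. The divergence theorem gives
$$\Phi_{i-1}=\int_{\partial K}(N_K\cdot\nu)\,\chi_i(x\cdot\nu-h)\,dS,\qquad N_K\,dS=a^{d-2}\Big(Y',-\frac{X'}{\sin\varphi}\,\omega'\Big)d\omega.$$
Since $\omega'\cdot\xi'=(P\cdot\nu-X\nu_1)/(ab)$, we have $N_K\cdot\nu\,dS=\big(B+\tilde B\,(P\cdot\nu-h)\big)d\omega$ with regular $B(u,v)$ and $\tilde B(u,v)$. Thus $\Phi_{i-1}=L_i[B]1+(i+1)L_{i+1}[\tilde B]1$, which is regular by (6). ∎

### The equations

Put $G=A_{jj}\,e^{\psi(u)}$. Define $\mathcal F(U,\varepsilon)=(\mathcal F_1,\mathcal F_2,\mathcal F_3)$ as follows. For $j\le0$,
$$\mathcal F_1=h-t,\qquad\mathcal F_2=\Phi_j-\beta_j(t)+\Phi_{j-1}\cdot(h-t).$$
For $j=1$,
$$\mathcal F_1=\frac{\beta_0(t)-\Phi_0}{\Phi_{-1}},\qquad\mathcal F_2=\Phi_1-\beta_1(t)+\beta_0(t)(h-t).$$
In all cases,
$$\mathcal F_3=\log G_+-\log G_-.$$
The map $\mathcal F$ is regular. Its components are $\pi$-periodic in $\theta$; the first two are even and the third is odd. If $\mathcal F=0$, then $K$ solves $(P_j)$. The third equation serves only to simplify the linearization.

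We write $\equiv$ for equality up to a regular expression that is bilinear in $\mathcal F$ and in the function or variation being acted on.

Apply (6) to $L_j(e^\psi g)$, decompose $G$ by (4), and use (5) on the term $QG^\sharp$. Since $G_+-G_-$ is a regular multiple of $\mathcal F_3$, we obtain
$$L_j(e^\psi g)\equiv\bar G\,Hg,\qquad H=T_j(c)+T_{j+1}[B_1]+T_{j+2}[B_2].\tag{7}$$
Here $B_1,B_2$ are regular functions of $U$ that vanish at $U_*$.

### The linearization

Let $\dot U=(\dot\gamma,\dot\alpha,\dot\psi)$ be a variation at fixed $\varepsilon$. Put $J=a^{d-2}\det(\gamma,\gamma')$, and define $g,w,\zeta,\eta$ by
$$\dot\gamma=(g/J)\gamma+w\gamma',\qquad\dot\nu=\zeta\nu',\qquad\eta=\dot h-\zeta h'.\tag{8}$$
Here $g$ is an arbitrary even $\pi$-periodic function, and $w$ is an arbitrary odd one. The normal flux of the boundary is $g\,d\omega$.

Put $\Gamma_\pm=\gamma'_\pm\cdot\nu$; at the base point, $\Gamma_\pm=\mp\sin\alpha_*$. Let $Mg=(L_0g)/\Phi_{-1}$ if $j=1$, and $M=0$ otherwise.

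**Lemma 4.** *We have*
$$w_+-w_-+2\dot\alpha=\frac{\eta-h\,(g/J)_+}{\Gamma_+}-\frac{\eta-h\,(g/J)_-}{\Gamma_-},\tag{9}$$
$$\dot{\mathcal F}_1\equiv\eta-Mg,\qquad\dot{\mathcal F}_2\equiv\bar G\,H(e^{-\psi}g),\qquad\dot{\mathcal F}_3=\dot\psi_+-\dot\psi_-+\mathcal N(\dot\gamma,\dot\alpha),\tag{10}$$
*where $\mathcal N$ is regular and linear. The right side of (9) is even for any even $g,\eta$.*

*Proof.* Vary the identity $\gamma_\pm\cdot\nu=h$ and subtract $\zeta$ times its $\theta$-derivative. This gives
$$h\,(g/J)_\pm+(w_\pm\pm\dot\alpha-\zeta)\Gamma_\pm=\eta.$$
Eliminating $\zeta$ yields (9). The parity statement follows from $\Gamma_+(-\theta)=-\Gamma_-(\theta)$.

Varying the body and the hyperplane separately gives
$$\dot\Phi_i=L_ig-\Phi_{i-1}\eta+\zeta\Phi_i'.$$
For $j\le0$ it follows that
$$\dot{\mathcal F}_1=\eta+\zeta\mathcal F_1',\qquad\dot{\mathcal F}_2=L_jg+\zeta\mathcal F_2'+\mathcal F_1(\dot\Phi_{j-1}-\zeta\Phi_{j-1}').$$
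For $j=1$ it follows that
$$\dot{\mathcal F}_1=\eta-Mg+\zeta\mathcal F_1'-\mathcal F_1\frac{\dot\Phi_{-1}-\zeta\Phi_{-1}'}{\Phi_{-1}},\qquad\dot{\mathcal F}_2=L_1g+\zeta\mathcal F_2'+\Phi_{-1}\mathcal F_1\eta.$$
Now use (7). The formula for $\dot{\mathcal F}_3$ holds because $A_{jj}$ does not depend on $\psi$. ∎

## 5. Approximate solutions

Put $\sigma=2/((t_*-\varpi)\rho_p)$, which is well defined by (A2).

**Lemma 5.** *For every $k_0\ge2$ there is a polynomial $U_0(\varepsilon)$, with trigonometric polynomial coefficients and $U_0(0)=U_*$, such that:*

1. *$\|\mathcal F(U_0(\varepsilon),\varepsilon)\|_{1,0}=O(|\varepsilon|^{k_0})$.*
2. *The body has radial function $1+\varepsilon\sigma R_p+O(\varepsilon^2)$, and $\alpha=\alpha_*+\alpha_1\varepsilon+O(\varepsilon^2)$ with $\alpha_1>0$.*
3. *For each fixed $l\in\mathcal R$, the operator $H$ at $U_0(\varepsilon)$ satisfies*
$$\Pi HR_l=\varepsilon\,\kappa_{j-1,l}(t_*)\,(2\rho_l/\rho_p-1)R_l+O(\varepsilon^2).\tag{11}$$

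*Proof.* We construct formal power series in $\varepsilon$ and then truncate them.

*Step 1: the body.* For a small even polynomial $f(u)$, let $K^f$ have radial function $\varrho=(1+d\,f)^{1/d}$. In polar coordinates, as distributions in $h$,
$$\Phi_i(K^f;\xi,h)=\beta_i(h)+\int_{\mathbb S}\int_0^{f(u)}\chi_i(\varrho_s\,\omega\cdot\xi-h)\,ds\,d\omega,\qquad\varrho_s=(1+sd)^{1/d}.$$
The Taylor term of order $k$ in $f$ is therefore
$$\frac1{k!}\,\partial_s^{k-1}\big[\varrho_s^i\,T_i(h/\varrho_s)\big]_{s=0}\,(f^k).$$
All these operators are diagonal in the basis $R_n$, so they preserve even polynomials. The first two terms are $T_if$ and $\frac12(iT_i+hT_{i-1})(f^2)$.

Define $h(\xi)$ by $h=t$ if $j\le0$, and by $\Phi_0(K^f;\xi,h)=\beta_0(t)$ if $j=1$. Then $h=t+M_*f$ to first order. Let $\mathcal E(f,\varepsilon)(\xi)$ be the expression $\mathcal F_2$ evaluated at $(K^f;\xi,h(\xi))$. The Taylor coefficients of $h$ and $\mathcal E$ send even polynomials to even polynomials. Expanding to second order gives
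$$\mathcal E=Tf+\mathcal Q(f,\varepsilon)+\text{terms of order}\ge3,$$
$$\mathcal Q=-\varepsilon T_{j-1}f+\tfrac12(jT+t_*T_{j-1})(f^2)-\tfrac12(M_*f)(T_{j-1}f),$$
with all operators evaluated at $t_*$.

By (A1), $\Pi(R_pR_l)=\rho_lR_l$ for $l\in\mathcal R$. Also, $M_*$ is a scalar multiple of $T_{j-1}$. The choice of $\sigma$ therefore gives
$$\Pi\mathcal Q(\sigma R_p,1)=\kappa_{j-1,p}\big(-\sigma+\tfrac12\sigma^2(t_*-\varpi)\rho_p\big)R_p=0,$$
$$\Pi\,\partial_f\mathcal Q(\sigma R_p,1)R_l=\kappa_{j-1,l}\,(2\rho_l/\rho_p-1)R_l\qquad(l\in\mathcal R).\tag{12}$$
The coefficients in (12) are nonzero by (3).

Start with $f=\varepsilon\sigma R_p$. Suppose $\mathcal E=\varepsilon^kF+O(\varepsilon^{k+1})$, with $F$ an even polynomial. If $k=2$, then $\Pi F=0$. If $k\ge3$, then by (12) we can achieve $\Pi F=0$ by adding to $f$ a term $\varepsilon^{k-1}\tilde f$, with $\tilde f$ a polynomial in the range of $\Pi$. Adding $-\varepsilon^kT^{-1}F$ then removes $F$. This produces a formal solution $f(\varepsilon)$ of $\mathcal E=0$ with polynomial coefficients.

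*Step 2: the parametrization.* In the meridian plane, consider the line with normal angle $\vartheta$ and height $h(\vartheta)$. It meets $\partial K^f$ at the polar angles $\vartheta+\Theta(\vartheta)$ and $\vartheta-\Theta(-\vartheta)$, where
$$\varrho(\vartheta+\Theta)\cos\Theta=h(\vartheta).$$
The series $\Theta=\alpha_*+\varepsilon\Theta_1+\cdots$ has $\pi$-periodic trigonometric polynomial coefficients, and
$$\Theta_1\sin\alpha_*=\sigma t_*R_p(\cos(\vartheta+\alpha_*))-\sigma\varpi R_p(\cos\vartheta)-1.$$
By (3), the mean of $\Theta_1$ is
$$\alpha_1=(2\rho_\infty/\rho_p-1)/\sin\alpha_*>0.$$

We seek $\alpha(\varepsilon)$ and odd $\pi$-periodic series $\hat w,\hat\zeta=O(\varepsilon)$ satisfying
$$\hat w(\theta+\alpha)-\hat\zeta(\theta)+\alpha=\Theta(\theta+\hat\zeta(\theta)).\tag{13}$$
At order $k$, this prescribes $\hat w_k(\theta+\alpha_*)-\hat\zeta_k(\theta)+\alpha_k$ to be a known $\pi$-periodic trigonometric polynomial. The only obstructions are terms $\cos l\theta$ with $l>0$ and $\sin l\alpha_*=0$. There are none if $\alpha_*/\pi$ is irrational.

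In the exceptional case, the obstructed frequencies are the multiples of $2(p+1)$. They are absent at order one, because $\Theta_1$ has degree at most $p$. At order $k\ge2$, add $\varepsilon^{k-1}z$ to both $\hat w$ and $\hat\zeta$, where $z$ is a sine polynomial with these frequencies. Since $z(\theta+\alpha_*)=z(\theta)$, the lower orders of (13) are unchanged. The error at order $k$ changes by $\alpha_1z'-\Theta_1'z$. The product $\Theta_1'z$ contains no obstructed frequency, and $\alpha_1\ne0$. So a suitable $z$ removes the obstruction.

Let $\gamma(\varphi)$ be the point of the meridian with polar angle $\varphi+\hat w(\varphi)$. By (13) and its reflection, $\gamma_\pm(\theta)$ are the endpoints of the chord with normal angle $\theta+\hat\zeta(\theta)$. Hence $\mathcal F_1=\mathcal F_2=0$ formally.

*Step 3: the multiplier.* The operations used to construct $A_{jj}$ preserve series with trigonometric polynomial coefficients. At each order, $\mathcal F_3=0$ therefore prescribes $\psi_k(\theta+\alpha_*)-\psi_k(\theta-\alpha_*)$ to be a known odd $\pi$-periodic trigonometric polynomial. This is solvable if $\alpha_*/\pi$ is irrational. In the exceptional case take $\psi=\log a$, which gives $G=1/b(v)$ and $\mathcal F_3=0$.

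Truncating the series at order $k_0$ gives $U_0$. The map $\varepsilon\mapsto\mathcal F(U_0(\varepsilon),\varepsilon)$ is smooth in $\|\cdot\|_{1,0}$, and its Taylor coefficients below order $k_0$ vanish. This proves assertions 1 and 2.

*Step 4: the resonant block.* We have
$$\partial_f\mathcal E\,\dot f(\xi)=\int_{\mathbb S}\chi_j(\varrho(\omega)\,\omega\cdot\xi-h(\xi))\,\dot f(\omega)\,d\omega.$$
The variation of $h$ does not contribute: $h$ is fixed if $j\le0$, and the expression $\mathcal F_2$ is stationary in $h$ if $j=1$.

Thus $L_j$ is obtained from $\partial_f\mathcal E$ by the changes of variables of Step 2. By (7), on each fixed polynomial,
$$H=\mathcal X_1(\varepsilon)\,\partial_f\mathcal E\,\mathcal X_2(\varepsilon)+O(\varepsilon^2),\qquad \mathcal X_1(0)=\mathcal X_2(0)=\mathrm{Id},$$
where each $\mathcal X_i$ is a change of variables followed by a multiplication. Since $\Pi T=T\Pi=0$, the derivatives of $\mathcal X_1$ and $\mathcal X_2$ do not contribute to $\Pi H\Pi$ at first order. So (11) follows from (12). ∎

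## 6. Inverting the linearization

The constants are chosen in the following order.

1. Large integers $s$ and $C_0$, depending only on $d,j,t_*$, which account for the fixed losses of derivatives below.
2. The order $k_0$, specified in §7, and the corresponding $U_0$.
3. Any sufficiently large integer $n_0$.
4. Any sufficiently small $\delta$ that is a negative power of $2$.

Constants implicit in $\lesssim$ and $\gtrsim$ are independent of $n_0$, $\delta$, $r$ and the truncation order $N$. Let $I=[\delta,2\delta]$ or $I=[-2\delta,-\delta]$. In this section we assume
$$\varepsilon\in I,\qquad\tfrac12\le r\le1,\qquad\|U-U_0(\varepsilon)\|_{r,s}\le\delta^2.\tag{14}$$

### The matrix of $H$

For even $m,n$, write $HR_n=\sum_mH_{mn}R_m$ and
$$\langle m\rangle^\mu H_{mn}=\Lambda_n(\alpha)\mathbf 1_{m=n}+S_{mn},\qquad D_n=\Lambda_n(\alpha)+S_{nn}.$$
We claim that
$$|S_{mn}|\lesssim\frac{\delta\,e^{-r|m-n|}}{\langle\max(m,n)\rangle\,\langle m-n\rangle^9},\qquad|S_{nn}(U)-S_{nn}(\tilde U)|\lesssim\|U-\tilde U\|_{1/2,s}.\tag{15}$$

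To see this, expand $B_1,B_2$ in products $R_{k}(u)R_{k'}(v)$. Multiplication by $R_k$ has a nonnegative matrix with bandwidth $k$ and column sums $1$. So the $(m,n)$ entry of $R_{k'}T_i(c)R_k$ vanishes if $|m-n|>k+k'$. Otherwise it is at most the maximum of $|\kappa_{i,l}|$ over those $l$ with $|l-n|\le k$ and $|l-m|\le k'$.

For $i\ge j+1$ we have $|\kappa_{i,l}|\lesssim\langle l\rangle^{-\mu-1}$. After multiplication by $\langle m\rangle^\mu$, the entry is therefore
$$\lesssim\langle k+k'\rangle^{\mu+1}\langle\max(m,n)\rangle^{-1}.$$
If $s$ is large, $B_1$ and $B_2$ are $O(\delta)$ in a norm with enough derivatives to sum these bounds. This gives the first estimate. The second follows in the same way, because $B_1,B_2$ are regular and an $\alpha$-derivative of $\kappa_{i,l}$ costs one factor $\langle l\rangle$.

### Nonresonance

Define the decreasing sequence
$$\Delta_n=\begin{cases}\delta\,\langle n\rangle^{-3/4},&n\le\delta^{-3},\\ \langle n\rangle^{-3/2},&n>\delta^{-3}.\end{cases}$$
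Call $U$ *$N$-nonresonant* if
$$|\sin k\alpha|\ge\delta^2k^{-2}\quad(1\le k\le N),\qquad|D_n|\ge\Delta_n\quad(n_0<n\le N,\ n\text{ even}).\tag{16}$$
Let $H_N=(H_{mn})_{m,n\le N}$.

**Lemma 6.** *If (14) and (16) hold with $N\ge1/\delta$, then $H_N$ is invertible. In the norm $\|\sum g_nR_n\|=\sum|g_n|e^{rn}$, its inverse has norm $\lesssim N^{\mu+2}$.*

*Proof.* First let $n\le n_0$. If $n\notin\mathcal R$, then $|D_n|\ge|\Lambda_n(\alpha_*)|/2$ for small $\delta$.

If $n\in\mathcal R$, then (11) and (3) give $|D_n|\gtrsim\delta$. The constant is independent of $n_0$, because
$$\langle n\rangle^\mu|\kappa_{j-1,n}(t_*)|=|\Lambda_n'(\alpha_*)|/\sin\alpha_*$$
is bounded below on $\mathcal R$, by (2) and the simplicity of the zeros. Together with (16), this gives $|D_n|\gtrsim\Delta_n$ for all even $n\le N$.

Put $W_{mn}=S_{mn}|D_mD_n|^{-1/2}$ for $m\ne n$, and $W_{nn}=0$. Write $k=|m-n|$ and $\bar n=\max(m,n)$. We estimate $|W_{mn}|e^{rk}$ in four cases.

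*(a) $\bar n\le n_0$.* If at least one index is outside $\mathcal R$, the quantity is $O_{n_0}(\delta^{1/2})$. If both lie in $\mathcal R$, then (11) and (14) give $S_{mn}=O_{n_0}(\delta^2)$, so the quantity is $O_{n_0}(\delta)$.

*(b) $n_0<\bar n\le\delta^{-3}$.* Both $|D_m|$ and $|D_n|$ are $\gtrsim\delta\bar n^{-3/4}$. By (15), the quantity is $\lesssim n_0^{-1/4}k^{-9}$.

*(c) $\bar n>\delta^{-3}$ and $k\ge\bar n^{1/12}$.* Both $|D_m|$ and $|D_n|$ are $\gtrsim\bar n^{-3/2}$. The quantity is $\lesssim\delta\bar n^{1/2}k^{-9}\le\delta k^{-3}$.

*(d) $\bar n>\delta^{-3}$ and $k<\bar n^{1/12}$.* By (16), (2) and (15),
$$\bar n^{-5/6}\le\delta^2k^{-2}\le|\sin(x_m-x_n)|\le|\cos x_m|+|\cos x_n|\lesssim|D_m|+|D_n|+\bar n^{-1}.$$
For small $\delta$ the term $\bar n^{-1}$ can be absorbed. So one of $|D_m|,|D_n|$ is $\gtrsim\delta^2k^{-2}$, while the other is $\gtrsim\bar n^{-3/2}$. The quantity is $\lesssim\bar n^{-1/4}k^{-8}\le\delta^{3/4}k^{-8}$.

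Taking $n_0$ large and then $\delta$ small gives
$$\sup_n\sum_m|W_{mn}|e^{r|m-n|}\le\tfrac12.$$
With $D=\operatorname{diag}(D_n)$, we have
$$\operatorname{diag}(\langle m\rangle^\mu)\,H_N=|D|^{1/2}(\operatorname{sgn}D+W)|D|^{1/2}.$$
The middle factor has an inverse of norm at most $2$. Since $\Delta_N\gtrsim N^{-2}$, the lemma follows. ∎

**Lemma 7 (Newton step).** *Assume (14) and (16) with $N\ge1/\delta$, and suppose $\|\mathcal F(U,\varepsilon)\|_{r,0}\le E\le N^{-2C_0}$. Put $r'=r-C_0N^{-1/2}$. Then there is $\dot U$ with*
$$\|\dot U\|_{r',s}\le N^{C_0}E,\qquad\|\mathcal F(U+\dot U,\varepsilon)\|_{r',0}\le N^{C_0}E\,\big(E+e^{-\sqrt N}\big).$$

*Proof.* Reducing $r$ by $N^{-1/2}$ recovers any fixed number of derivatives at the cost of a fixed power of $N$. It also multiplies the norm of a tail of degree greater than $N$ by at most $e^{-\sqrt N}$.

We solve the triangular system (9)–(10) in four steps.

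1. Truncate the Gegenbauer expansion of $-\mathcal F_2/\bar G$ at degree $N$, apply $H_N^{-1}$, and multiply by $e^\psi$. Call the result $g$.
2. Insert $g$ and $\eta=Mg-\mathcal F_1$ into the right side of (9), and truncate its Fourier series at degree $N$. The mean determines $\dot\alpha$. The other coefficients determine $w$, by division by $2\sin k\alpha$.
3. Define $\dot\gamma$ by (8).
4. Solve $\dot\psi_+-\dot\psi_-=-\mathcal F_3-\mathcal N(\dot\gamma,\dot\alpha)$, after truncating the right side at degree $N$. That side is odd, so there is no mean to remove.

We have used a fixed number of regular operations, Lemma 6, and divisions by numbers of size at least $N^{-4}$. After a fixed number of reductions of $r$, we therefore have $\|\dot U\|\le N^CE$, and each discarded tail has norm at most $N^Ce^{-\sqrt N}E$.

The coefficient of $\eta$ in (9) is close to the nonzero constant $-2/\sin\alpha_*$. So the actual $\eta$ of the variation $\dot U$ differs from $Mg-\mathcal F_1$ by a regular multiple of a discarded tail.

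The terms suppressed by $\equiv$ in (10) are at most $N^CE^2$. So is the quadratic Taylor remainder of $\mathcal F$. Multiplicative constants are absorbed by $N\ge1/\delta$, so none of the exponents depends on $k_0$ or $n_0$. Choose $C_0$ larger than these exponents and than the number of reductions of $r$. ∎

## 7. Proof of Theorem 1

We take Newton steps only at the points of a grid in $I$, and interpolate the corrections linearly. This gives Lipschitz dependence on $\varepsilon$ without differentiating any inverse operator.

### The iteration

Put $C_1=2C_0+10$ and $k_0=2C_1$. Let $N_0=1/\delta$, and let $N_{k+1}$ be the largest power of $2$ not exceeding $N_k^{3/2}$. Set
$$\ell_k=N_k^{-C_1},\qquad E_k=N_k\ell_k^2,\qquad r_0=1,\qquad r_{k+1}=r_k-C_0N_k^{-1/2}.$$
Then $\ell_{k+1}\ge\ell_k^{3/2}$, and $r_k\ge1/2$ for small $\delta$. The partitions of $I$ into closed intervals of length $\ell_k$, called intervals of *level $k$*, are nested.

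We construct maps $U_k$ on $I$, together with families of *good* intervals of level $k$, such that:

- **(i)** $U_{k+1}-U_k$ is continuous, and affine on each interval of level $k+1$. In $\|\cdot\|_{r_{k+1},s}$, it has size at most $\ell_k$ and Lipschitz constant at most $2N_k^{-4}$.
- **(ii)** $\|\mathcal F(U_k(\varepsilon),\varepsilon)\|_{r_k,0}\le E_k$ on every good interval of level $k$.

Start with $U_0$ from Lemma 5, and declare all intervals of level $0$ good. Property (ii) holds because $E_0=\delta^{k_0-1}$. Property (i) will ensure (14) at every stage, since $\sum\ell_k\le\delta^2$.

Suppose $U_k$ has been constructed. Call an interval of level $k+1$ good if it lies in a good interval of level $k$ and $U_k$ is $N_k$-nonresonant at both of its endpoints.

At the endpoints of these intervals, let $U_{k+1}-U_k$ be the correction from Lemma 7. At the other grid points, let it be zero. Interpolate linearly. The corrections have size at most $N_k^{C_0+1}\ell_k^2\le\ell_k$, and the slopes are at most
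$$2N_k^{C_0+1}\ell_k^2/\ell_{k+1}\le2N_k^{C_0+1}\ell_k^{1/2}=2N_k^{-4}.$$
This proves (i).

At the endpoints of a good interval of level $k+1$, the new error is at most
$$2N_k^{C_0}E_k^2\le\ell_k^3\le\ell_{k+1}^2.$$
On that interval, $U_{k+1}$ is $U_0$ plus an affine function of bounded slope. Hence $\varepsilon\mapsto\mathcal F(U_{k+1}(\varepsilon),\varepsilon)$ has second derivative bounded independently of $k$. The error is therefore $\lesssim\ell_{k+1}^2$ on the whole interval, which proves (ii).

The maps $U_k$ converge on all of $I$, in $\|\cdot\|_{1/2,s}$, to a map $U_\infty$. The difference $U_\infty-U_0$ has size at most $\delta^2$ and Lipschitz constant $\lesssim\delta^4$.

### The set of parameters

Let $\mathcal C_I$ be the compact set of $\varepsilon\in I$ for which $U_\infty(\varepsilon)$ satisfies (16) for every $N$, with the right sides doubled.

Let $\varepsilon\in\mathcal C_I$, and choose nested intervals of all levels containing it. If $\varepsilon'$ is an endpoint of the one of level $k+1$, then
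$$\|U_k(\varepsilon')-U_\infty(\varepsilon)\|_{1/2,s}\lesssim\ell_k.$$
By (2) and (15), the left sides in (16) with indices at most $N_k$ differ at these two points by $\lesssim N_k\ell_k$. This is smaller than the corresponding right sides, which are at least $N_k^{-4}$. So $U_k(\varepsilon')$ is $N_k$-nonresonant.

By induction, all the chosen intervals are good. Property (ii) then gives
$$\mathcal F(U_\infty(\varepsilon),\varepsilon)=0\qquad(\varepsilon\in\mathcal C_I).$$

### The measure estimate

Since $\alpha_1>0$, the $\alpha$-component of $U_\infty$ is a bi-Lipschitz function of $\varepsilon\in I$, with uniform constants. We may therefore use $\alpha$ as the parameter. It ranges over an interval of length $\lesssim\delta$.

The condition on $\sin k\alpha$ excludes a set of measure $\lesssim(1+k\delta)\delta^2k^{-3}$.

Suppose $n>n_0$ and $|D_n|<2\Delta_n$. Then $|\cos x_n|\le1/2$, by (2) and (15). This confines $\alpha$ to $\lesssim1+n\delta$ intervals. On each of them $\Lambda_n'$ has constant sign and size $\gtrsim n$, while $S_{nn}$ has Lipschitz constant $\lesssim1$. As $n_0$ is large, the condition on $D_n$ excludes a set of measure $\lesssim(1+n\delta)\Delta_n/n$.

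Summing over $k$ and $n$ gives
$$|I\setminus\mathcal C_I|\lesssim\delta\,\big(n_0^{-3/4}+\delta^{1/4}\big).\tag{17}$$

Now let $\delta\to0$ through powers of $2$, and let $n_0=n_0(\delta)\to\infty$ slowly enough that the smallness requirements on $\delta$ hold. By (17), the union $\mathcal C$ of the sets $\mathcal C_I$ has density one at $0$.

For $\varepsilon\in\mathcal C$, the body defined by $U_\infty(\varepsilon)$ solves $(P_j)$. It is an origin-symmetric body of revolution. Its parametrization $P$ is real-analytic and $C^2$-close to the identity of $\mathbb S$, so it is convex with positive Gauss curvature. Its radial function $1+\varepsilon\sigma R_p+O(\varepsilon^2)$ is not constant, so it is not a ball. Together with Lemma 2, this proves Theorem 1, and hence Theorems B and C. ∎

## 8. Proof of Theorem A

Let $K=-K$ solve $(P_1)$. Let $K_\nu=K\cap\{x\cdot\nu\ge h\}$ be its cap of volume $\beta_0(t)$ in direction $\nu$, and put $z(\nu)=\int_{K_\nu}x\,dx$. Then
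$$z(\nu)\cdot\nu=\Phi_1+\beta_0(t)h=\beta_1(t)+\beta_0(t)t=:e$$
is independent of $\nu$.

For any unit vector $\tilde\nu$, the cap $K_{\tilde\nu}$ maximizes $\int x\cdot\tilde\nu\,dx$ among subsets of $K$ of volume $\beta_0(t)$. Hence $z(\nu)\cdot\tilde\nu\le e$ for all $\tilde\nu$, with equality at $\tilde\nu=\nu$. It follows that $z(\nu)=e\nu$.

The centroid of $K$ is the origin, so $K$ floats in every position at density $\mathcal D=\beta_0(t)/|K|$. Taking complementary caps shows that it also does so at density $1-\mathcal D$.

It remains to transfer the measure estimate from $\varepsilon$ to the density. Let $K_\varepsilon$ be the body defined by $U_\infty(\varepsilon)$, for any $\varepsilon\in I$, and put $\mathcal D(\varepsilon)=\beta_0(t_*+\varepsilon)/|K_\varepsilon|$.

The volume $\frac1d\int_{\mathbb S}J\,d\omega$ is regular. Its derivative along $U_0$ vanishes at $\varepsilon=0$, because $\int_{\mathbb S}R_p\,d\omega=0$. Therefore
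$$\mathcal D(\varepsilon)=\mathcal D_*-\frac{\beta_{-1}(t_*)}{|\mathbb B|}\,\varepsilon+O(\delta^2),\qquad\mathcal D_*=\frac{\beta_0(t_*)}{|\mathbb B|},$$
and the remainder has Lipschitz constant $O(\delta)$ on $I$. By (17), the union of the compact sets $\mathcal D(\mathcal C_I)$ has density one at $\mathcal D_*$.

By Lemma 2, the numbers $\mathcal D_*$ are dense in $(0,1/2)$, and there are countably many of them. Together with the symmetry $\mathcal D\mapsto1-\mathcal D$, this shows that the set of densities is large. For $d=3$ and $t_*=1/\sqrt7$,
$$\mathcal D_*=\frac{2-3t_*+t_*^3}4=\frac12-\frac5{7\sqrt7}.\qquad∎$$
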